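# The peak amplitude of arrested collapse in the weakly dissipative Ginzburg–Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how large a solution of the planar cubic complex Ginzburg–Landau equation becomes when weak dissipation arrests a Schrödinger collapse. Let $\nu\ge0$ be the viscosity, $\kappa\ge0$ the nonlinear damping coefficient, and $\delta=\nu+2\kappa$. For every radial $H^2$ datum with negative energy and slightly supercritical mass, the first peak of the amplitude is shown to be $\exp\big((C_*+o(1))\,\delta^{-1}|\log\delta|^{-3}\big)$ as $\delta\to0$. The constant $C_*$ is explicit and independent of the datum, and no relation between $\nu$ and $\kappa$ is assumed. The proof combines a local virial estimate, a sharp bound for the energy produced by dissipation, and a duality estimate for the radiated mass.

**Keywords:** Ginzburg–Landau equation; Nonlinear damping; Inviscid limit; Wave collapse; Log-log law

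## 1. Introduction

The focusing cubic Schrödinger equation in the plane is the basic model of self-focusing in optics and plasma physics. Its solutions can become infinite in finite time. In a physical medium the collapse is stopped by weak effects, such as multiphoton absorption or viscosity, and it leaves a spike of finite height. Such spikes are the elementary events in theories of optical turbulence [8] and of hard turbulence in the Ginzburg–Landau equation [3].

We consider
$$u_t=(i+\nu)\Delta u+(i-\kappa)|u|^2u,\qquad x\in\mathbb R^2,\ t>0,\tag{1.1}$$
with initial value $u(x,0)=u_0(x)$. Here $\nu,\kappa\ge0$, and we put $\delta=\nu+2\kappa$. For $\nu=0$ this is the Schrödinger equation with critical nonlinear damping. We ask how high the spike is when $u_0$ is fixed and $\delta\to0$.

On the formal side, the question has been studied by modulation theory [14]. Fibich and Levy [12] treated the Ginzburg–Landau equation, and Fibich [9] and Fibich and Klein [10, 11] treated nonlinear damping. The width $L$ of the collapsing core is modelled by a system of the form
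$$L_{tt}=-\beta L^{-3},\qquad L^2\beta_t=-c_1e^{-\pi/\sqrt\beta}-c_2\delta,\tag{1.2}$$
whose two loss terms describe radiation and dissipation. It predicts an arrest at a width that is exponentially small in $\delta$. If radiation is neglected, the amplitude is $e^{c/\delta}$ with $c$ depending on the datum.

On the rigorous side, Merle and Raphaël [15–18] described the undamped collapse, and Darwich [5] showed that it survives linear damping. Global existence under stronger dissipation was studied in [1, 2, 6, 7, 19]. In particular, Darwich [6] proved that critical nonlinear damping of any strength prevents blow-up. The Strichartz argument for global existence gives the upper bound $e^{C/\delta}$. We know of no quantitative lower bound for the peak, and of no justification of (1.2) up to the arrest.

In this paper, we find the exact asymptotics. Let $Q$ be the ground state. For radial data with negative energy and mass slightly above that of $Q$, Theorem 4.1 states that
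$$\log(\text{first peak of }\|u\|_\infty)\sim\frac{C_*}{\delta|\log\delta|^3},\qquad C_*=\frac{\pi^3\|xQ\|_2^2}{12\|Q\|_2^2}.\tag{1.3}$$
This agrees with (1.2) when both loss terms are kept. Radiation erases the dependence on the datum before dissipation takes effect, and it produces the cube of the logarithm.

The approximate self-similar profiles, the local virial estimate and the use of the mass flux through a large circle are due to Merle and Raphaël [15, 17, 18]. We prove the versions needed for (1.1). The further difficulty is that the energy is not conserved and eventually governs the motion, so its growth must be estimated with the sharp constant. We also bound the radiation from below by testing against an explicit linear solution, in place of the corrected profile of [18].

Section 2 collects known results and technical lemmas. Section 3 derives the modulated equations. Section 4 follows the solution through the collapse and its arrest, and Section 5 gives conclusions.

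## 2. Preliminaries

### 2.1. Notation and known results

We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$, $\langle f,g\rangle=\int f\bar g$ and $(f,g)=\operatorname{Re}\langle f,g\rangle$. The operator $\Lambda=1+y\cdot\nabla$ is skew-symmetric. The mass and energy are
$$M(u)=\|u\|^2,\qquad E(u)=\tfrac12\|\nabla u\|^2-\tfrac14\|u\|_4^4 .$$
Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^3=0$, and set
$$M_*=\|Q\|^2,\qquad d_0=\tfrac14\|yQ\|^2 .$$
Then $\|\nabla Q\|^2=M_*$ and $\|Q\|_4^4=2M_*$. Weinstein's inequality [20] reads
$$\|f\|_4^4\le 2M_*^{-1}\|f\|^2\|\nabla f\|^2 .\tag{2.1}$$

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$ and $\chi'<0$ on $(1,2)$. Put $\chi_A(y)=\chi(|y|/A)$. For radial $\varepsilon=\varepsilon_1+i\varepsilon_2\in H^1$, let
$$H=\|\nabla\varepsilon\|^2+\int(1+|y|)^{-3}|\varepsilon|^2,\qquad Z=(\varepsilon,Q)^2+(\varepsilon,\Lambda Q)^2+(\varepsilon,i\Lambda Q)^2+(\varepsilon,i\Lambda^2Q)^2 .$$
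The Hardy and Sobolev inequalities give
$$H\lesssim\|\nabla\varepsilon\|^2+\int e^{-|y|}|\varepsilon|^2,\qquad \|(1+|y|)^{-3/2}\varepsilon\|_p\lesssim H^{1/2}\quad(2\le p\le6).\tag{2.2}$$

**Lemma 2.1.** (See [21] and [13].) *There are $c,C,A_0>0$ such that, for radial $\varepsilon\in H^1$ and $A\ge A_0$,*
$$\|\nabla\varepsilon\|^2+\int\chi_A|\varepsilon|^2-\int Q^2(3\varepsilon_1^2+\varepsilon_2^2)\ge cH-CZ,\tag{2.3}$$
$$B(\varepsilon):=\|\nabla\varepsilon\|^2+\int Q\,(y\cdot\nabla Q)(3\varepsilon_1^2+\varepsilon_2^2)\ge cH-CZ .\tag{2.4}$$

With $1$ in place of $\chi_A$ and $\|\varepsilon\|_{H^1}^2$ in place of $H$, (2.3) is Weinstein's coercivity estimate. Applying it to $\chi_{A/2}\varepsilon$ gives the stated form. For $Z=0$, (2.4) is the spectral property of Merle and Raphaël, whose numerically assisted proof in two dimensions is given in [13]. The general case follows by projection and (2.2).

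**Lemma 2.2.** (See [16, 18], with [13].) *There is $\alpha>0$ with the following property. If $u_0\in H^1$ is radial, $E(u_0)<0$ and $M(u_0)\le M_*+\alpha$, then the solution $U$ of (1.1) with $\delta=0$ blows up at a finite time $T$. As $t\to T$,*
$$\|\nabla U(t)\|^2\sim\frac{M_*}{2\pi}\,\frac{\log|\log(T-t)|}{T-t},$$
*and $e^{-i\gamma_0}\lambda_0U(\lambda_0\,\cdot\,,t)\to Q$ in $\dot H^1$ for suitable $\lambda_0(t)>0$ and $\gamma_0(t)\in\mathbb R$.*

We shall decrease $\alpha$ by an absolute factor when needed. From now on $u_0$ satisfies these hypotheses and belongs to $H^2$.

### 2.2. A priori bounds

**Lemma 2.3.** *For $0<\delta\le1$, the solution of (1.1) is global in $H^2$ and satisfies*
$$\int_0^\infty\|u\|_4^4\,dt\lesssim\delta^{-1},\qquad \|u(t)\|_{H^2}\lesssim e^{C/\delta}\|u_0\|_{H^2},\qquad \frac{dE}{dt}\lesssim\Big|\frac{dM}{dt}\Big|\,\|\nabla u\|^2 .\tag{2.5}$$
*Moreover, $u\to U$ in $C([0,t_0];H^2)$ as $\delta\to0$, for every $t_0<T$.*

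**Proof.** The operators $e^{(i+\nu)t\Delta}$ are contractions on the algebra $H^2$, and they converge strongly as $\nu\to0$. Duhamel's formula gives local existence and the last assertion. Direct computation gives
$$\frac{dM}{dt}=-2\nu\|\nabla u\|^2-2\kappa\|u\|_4^4,\tag{2.6}$$
$$\begin{aligned}\frac{dE}{dt}&=-(\Delta u+|u|^2u,\ \nu\Delta u-\kappa|u|^2u)\\&=\big(\tfrac\nu4+\kappa\big)\|u\|_6^6-\nu\big\|\Delta u+\tfrac12|u|^2u\big\|^2-\kappa\|\bar u\nabla u\|^2-2\kappa\|\operatorname{Re}\bar u\nabla u\|^2 .\end{aligned}\tag{2.7}$$
By (2.1) and (2.6), $\delta\|u\|_4^4\lesssim-dM/dt$. This proves the first bound. Together with $\|u\|_6^6\lesssim\|u\|_4^4\|\nabla u\|^2$, it also proves the third.

The Strichartz estimates for the pair $(4,4)$ hold uniformly in $\nu\ge0$, because the heat flow contracts every $L^p$. Also $\||u|^2u\|_{W^{2,4/3}}\lesssim\|u\|_4^2\|u\|_{W^{2,4}}$. Split the time axis into $O(1/\delta)$ intervals on which $\int\|u\|_4^4\,dt$ is small. The $H^2$ norm grows by a bounded factor on each, which gives the second bound and global existence. $\Box$

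We also need the local form of (2.6). For a radius $R=R(t)$,
$$\begin{aligned}\frac d{dt}\int\chi_R|u|^2={}&2\int\nabla\chi_R\cdot\operatorname{Im}(\bar u\nabla u)-\frac{R'}R\int(x\cdot\nabla\chi_R)|u|^2\\&+\nu\int\Delta\chi_R|u|^2-2\int\chi_R(\nu|\nabla u|^2+\kappa|u|^4).\end{aligned}\tag{2.8}$$

### 2.3. Self-similar profiles

Fix $0<\eta\le1/100$, and put
$$\Gamma(b)=e^{-(\pi-\eta)/|b|},\qquad \Gamma(0)=0,\qquad \mathcal A_b=\Delta-1+ib\Lambda .$$
The operator $\mathcal A_b$ is symmetric, and
$$\mathcal A_b\big(Pe^{-ib|y|^2/4}\big)=\big(\Delta P-P+\tfrac14b^2|y|^2P\big)e^{-ib|y|^2/4}.\tag{2.9}$$
Constants are independent of $\eta$ unless marked with a subscript.

**Lemma 2.4.** *For $|b|\le b_*(\eta)$ there are radial Schwartz functions $Q_b=P_be^{-ib|y|^2/4}$, smooth in $b$, with $P_b$ real and even in $b$, and $P_0=Q$. They satisfy*
$$\|Q_b\|^2=M_*+d_0b^2+O(b^4),$$
*and the error $\Psi_b=\mathcal A_bQ_b+|Q_b|^2Q_b$ satisfies $\|(1+|y|)^3\Psi_b\|_{H^1}^2\le\Gamma(b)$. The Taylor coefficients of $Q_b$ at $b=0$ do not depend on $\eta$.*

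**Lemma 2.5.** *For $0<b\le b_*(\eta)$, let $K=\cosh\frac\pi{2b}$. There is a smooth radial solution $\phi_b$ of $\mathcal A_b\phi_b=0$ with the following properties.*

1. *$|\phi_b|\le K$, $|\nabla\phi_b|\le K|y|$ and $|\partial_b\phi_b|\lesssim K(b^{-2}+|y|^2)$.*
2. *For $|y|\ge1/b$, $|\phi_b|\lesssim Kb^{-3/2}|y|^{-1}$ and $|\nabla\phi_b|\lesssim Kb^{-1/2}$.*
3. *$(1+|y|)^5(|Q_b|+|\nabla Q_b|)\,|\phi_b|\lesssim_\eta e^{1/b}$.*
4. *As $b\to0$, the function $|Q_b|^2Q_b\bar\phi_b$ converges in $L^1$ to a positive function.*

These two lemmas are proved in the appendices.

## 3. Modulated equations

In this section $\delta\ge0$. We write
$$u(x,t)=\frac{e^{i\gamma}}\lambda\,v\Big(\frac x\lambda,s\Big),\qquad\frac{ds}{dt}=\lambda^{-2},\qquad v=Q_b+\varepsilon,\tag{3.1}$$
and impose
$$(\varepsilon,\Lambda Q_b)=(\varepsilon,i\Lambda^2Q_b)=(\varepsilon,i\Lambda Q_b)=0 .\tag{3.2}$$
Pairing $\Lambda Q$, $iQ$, $-\frac i4|y|^2Q$ with $\Lambda Q$, $i\Lambda^2Q$, $i\Lambda Q$ gives a triangular matrix with diagonal $\|\Lambda Q\|^2$, $-\|\Lambda Q\|^2$, $d_0$. By the implicit function theorem, the parameters exist, are locally unique and are $C^1$ in time whenever a rescaling of $u$ is close to $Q$ in $L^4$, up to a phase.

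Set
$$\omega=|b|+H^{1/2},\qquad \mathcal E=\lambda^2E(u)=E(v),\qquad m_1=\frac{\lambda_s}\lambda+b,\qquad m_2=\gamma_s-1 .$$
We assume $\omega\le\omega_*(\eta)$, with $\omega_*$ small. The mass bound then gives $\|\varepsilon\|^2\le2\alpha$, and hence $\|\varepsilon\|_4^4\lesssim\alpha H$. The decomposition therefore persists while $\omega$ stays small. Equation (1.1) becomes
$$v_s=i(\mathcal A_bv+|v|^2v)+m_1\Lambda v-im_2v+\mathcal D,\qquad\mathcal D=\nu\Delta v-\kappa|v|^2v.\tag{3.3}$$
Differentiating (3.2) and inverting the same matrix, up to an error $O(\omega)$, we obtain
$$|m_1|+|m_2|+|b_s|\lesssim H^{1/2}+\Gamma^{1/2}+\delta .\tag{3.4}$$

The gradient of the energy at $Q_b$ is
$$E'(Q_b)=-Q_b+ib\Lambda Q_b-\Psi_b .\tag{3.5}$$
The scaling identity $(E'(f),\Lambda f)=2E(f)$ shows that $E(Q_b)=O(\Gamma^{1/2})$. Expanding $E(v)$ and using (3.2) gives $\mathcal E=-(\varepsilon,Q_b)+O(H+\Gamma^{1/2})$. In particular $|\mathcal E|\lesssim\omega$, and
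$$Z\lesssim\omega|\mathcal E|+\omega^2H+\Gamma .\tag{3.6}$$

**Lemma 3.1.** *Let $\beta_A=\int\chi_A|v|^2-M_*$, where $A\ge A_0$. Then*
$$d_0b^2+cH-3\mathcal E_+-C(b^4+A^{-1})\le\beta_A\le d_0b^2+C(b^4+H^{1/2}+A^3H).\tag{3.7}$$

**Proof.** The upper bound follows by expanding $|v|^2$. In $\beta_A+2\mathcal E$, the linear terms $\pm2(\varepsilon,Q_b)$ cancel by (3.5). Thus $\beta_A+2\mathcal E$ equals $d_0b^2$ plus the left side of (2.3), up to an error $O\big((\omega+\alpha)H+b^4+A^{-1}\big)$. Now use (2.3), (3.6) and $2\mathcal E+|\mathcal E|\le3\mathcal E_+$. $\Box$

**Lemma 3.2.** *We have*
$$b_s\ge c(H+\mathcal E_-)-\Big(\frac2{d_0}+C\omega\Big)\mathcal E_+-C(\Gamma+\delta).\tag{3.8}$$

**Proof.** By (3.2),
$$(v,i\Lambda Q_b)=(Q_b,i\Lambda Q_b)=\tfrac b2\|yP_b\|^2 .$$
Differentiate this identity. Since $i\Lambda$ is symmetric, we get
$$(d_0+O(\omega))\,b_s=(v_s,i\Lambda Q_b).$$
Insert (3.3). By (3.2), both $(v,\Lambda Q_b)$ and $(\Lambda v,i\Lambda Q_b)$ vanish. Hence
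$$(v_s,i\Lambda Q_b)=-(E'(v),\Lambda Q_b)+O(\delta).$$

For smooth compactly supported $\varepsilon$, the scaling identity gives
$$-(E'(v),\Lambda Q_b)=-2\mathcal E+(E'(Q_b),\Lambda\varepsilon)+(E'(v)-E'(Q_b),\Lambda\varepsilon).$$
By (3.5) and (3.2), the middle term equals $(\Lambda\Psi_b,\varepsilon)=O(\Gamma^{1/2}H^{1/2})$. Integration by parts turns the last term into $B(\varepsilon)+O((\omega+\alpha)H)$. After these integrations by parts the identity is continuous in $H^1$, so it extends to all $\varepsilon$ by density. The result follows from (2.4) and (3.6). $\Box$

**Lemma 3.3.** *We have*
$$\frac{dM}{ds}=-2\delta M_*(1+O(\omega)),\qquad\frac{dE}{ds}\le\delta M_*(1+C\omega)\lambda^{-2}.\tag{3.9}$$

**Proof.** The first formula follows from (2.6). For the second, rescale (2.7). Bound each of its three negative squares by
$$-\|f(v)\|^2\le-2(f(v),f(Q))+\|f(Q)\|^2 .$$
By (2.2) and $\|\varepsilon\|_6^6\lesssim H^2$, the resulting upper bound differs by $O(\delta\omega)$ from its value at $v=Q$. By the first line of (2.7), that value is $-(Q,\nu\Delta Q-\kappa Q^3)=\delta M_*$. $\Box$

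## 4. Theoretical analysis

We follow the solution through three stages, governed in turn by radiation, by dissipation and by the loss of supercritical mass. Put
$$N=\log(1/\lambda),\qquad \ell=|\log\delta| .$$

### 4.1. Entry into the collapse regime

**Lemma 4.1.** *There are times $t_0<T$, arbitrarily close to $T$, with the following property. For all small $\delta$, the decomposition (3.1) exists at $t_0$ with $b>0$. If $s(t_0)=s_0:=e^{\pi/b(t_0)}$, then*
$$\mathcal E(s_0)<0,\qquad H(s_0)+|\mathcal E(s_0)|\le s_0^{-1/2},\qquad\delta s_0\le1 .\tag{4.1}$$
*The number $s_0$ can be made arbitrarily large.*

**Proof.** First take $\delta=0$. By Lemma 2.2 and the Gagliardo–Nirenberg inequality, the decomposition exists near $T$ and $\omega\to0$. Also $\mathcal E<0$.

Suppose that $f=-b\ge0$ for all times near $T$, and normalize $s\ge1$. By (3.8), (3.4) and Young's inequality,
$$f_s\le-cH+C\Gamma,\qquad N_s\le-\frac f2+\frac1{2s}+\frac{CH}{f+1/s}+C\Gamma^{1/2}.$$
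For a suitable constant $C_1$ and small $f$, it follows that
$$\big(N+C_1\log(f+1/s)\big)_s\le\frac1{2s}.$$
Thus $N=O(1+\log s)$. On the other hand, Lemma 2.2 gives $s=O(|\log(T-t)|^2)$ and $N\ge\frac12|\log(T-t)|-O(1)$. This is a contradiction.

Hence $b>0$ at times arbitrarily close to $T$. Since $b\to0$, there are such times with $b_s\le0$ as well. At these times (3.8) gives
$$H+|\mathcal E|\lesssim\Gamma(b)=s_0^{-1+\eta/\pi}.$$
Lemma 2.3 transfers (4.1) to small $\delta>0$. $\Box$

We choose $\eta$ first, then $t_0$ so that $s_0$ is large, and finally $\delta$ small. In Sections 4.2 and 4.3, $o(1)$ denotes a quantity that is uniformly small when $s_0$ is large and $\eta$ is fixed.

### 4.2. Decay of the focusing rate

Let $[s_0,s_1)$ be the maximal interval on which
$$\frac\eta{\log s}<b<\frac{\pi+\eta}{\log s},\qquad H<b^3 .\tag{4.2}$$
Define
$$A=s^{1/20},\qquad\beta=\beta_A,\qquad X=\int|y\cdot\nabla\chi_A|\,|v|^2 .$$

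**Lemma 4.2.** *We have $\delta s_1\le2$. For $s_0\le s'\le s\le s_1$, the following estimates hold:*
$$N_s=(1+o(1))b,\qquad b_s\ge cH-Cs^{-1+\eta},\tag{4.3}$$
$$\beta(s)+\frac14\int_{s'}^sbX+(2-o(1))\delta M_*(s-s')\le\beta(s')+(s')^{-1/20},\tag{4.4}$$
$$H\lesssim b^4,\qquad\beta=d_0b^2+O(b^4),\qquad b(s)\le(1+o(1))\,b(s'),\tag{4.5}$$
$$\mathcal E_+\le(1+o(1))\frac{\delta M_*}{2b}.\tag{4.6}$$

**Proof.** On $[s_0,s_1)$ the mass lies between $M_*-o(1)$ and $M_*+\alpha$. So (3.9) gives $\delta(s-s_0)\le1$, and hence $\delta s\le2$. Moreover $\Gamma(b)\le s^{-1+\eta}$ by (4.2). Then (3.4) gives $m_1=O(b^{3/2})$, which proves the first part of (4.3).

Integrating the energy inequality in (3.9), and using $\mathcal E(s_0)<0$, we obtain
$$\mathcal E_+(s)\le(1+o(1))\,\delta M_*\int_{s_0}^s\exp\Big(-(2-o(1))\int_{s'}^sb\Big)\,ds'.\tag{4.7}$$
Thus $\mathcal E_+\lesssim\eta^{-1}\delta\log s\lesssim s^{-1+\eta}$, and (3.8) gives the second part of (4.3). Consequently, for $s'\le s\le2s'$,
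$$\int_{s'}^s(H+|b_s|)\lesssim1+(s-s')s^{-1+\eta},\qquad b(s')\le b(s)+C(s-s')s^{-1+\eta}.\tag{4.8}$$

Next apply (2.8) with $R=\lambda A$, for which $R_s/R\le-b/2$. In the time variable $s$, the second term is at most $-bX/2$. Since $Q_b$ decays rapidly, the first term is bounded by
$$CX^{1/2}A^{-1}(H+s^{-2})^{1/2}\le\frac b4X+\frac{C(H+s^{-2})}{bA^2}.$$
The remaining terms sum to $-(2+o(1))\delta M_*$. Integrate in $s$, and estimate $\int H$ on dyadic intervals by (4.8). This proves (4.4).

Now fix $s$. There is $s'\in[s-s^{1/2},s]$ with $s'\ge s_0$ and $H(s')\lesssim s^{-1/2}$. This follows from (4.1) if $s-s^{1/2}\le s_0$, and from (4.8) otherwise. Apply the upper bound in (3.7) at $s'$, and then use (4.4) and (4.8). Every fixed negative power of $s$ is $o(b^4)$, so
$$\beta(s)\le d_0b(s)^2+Cb(s)^4 .$$
The lower bound in (3.7) now gives the first two estimates in (4.5). The third follows from these and (4.4). Inserting it in (4.7) proves (4.6). $\Box$

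The next lemma shows that radiation keeps $b$ below the upper limit in (4.2).

**Lemma 4.3.** *At the end of the interval, $b(s_1)=\eta/\log s_1$.*

**Proof.** By (4.5), it suffices to exclude $b(s_1)=(\pi+\eta)/\log s_1$. Assume this equality. The last estimate in (4.5) forces $s_1>2s_0$. It also gives
$$b\ge\frac{\pi+\eta/2}{\log s_1}\qquad\text{on }I=[s_1/2,s_1].$$
Hence on $I$,
$$K^2\le s_1^{1-\eta/7},\qquad e^{1/b}\le s_1^{1/3}.\tag{4.9}$$

Let $\zeta$ be a smooth cutoff equal to $1$ on $[0,5/4]$ and to $0$ on $[7/4,\infty)$. Put $g=\zeta(|y|/A)\phi_b$. By (3.3),
$$\begin{aligned}\frac d{ds}\langle v,g\rangle={}&i\langle|v|^2v,g\rangle+i\langle v,\mathcal A_bg\rangle\\&-m_1\langle v,\Lambda g\rangle-im_2\langle v,g\rangle+\langle\mathcal D,g\rangle+\langle v,g_s\rangle .\end{aligned}\tag{4.10}$$
By Lemma 2.5(4), $\langle|Q_b|^2Q_b,g\rangle=c_0+o(1)$ for a constant $c_0>0$.

The function $\mathcal A_bg$ is supported in $\frac54A\le|y|\le\frac74A$, where $|y\cdot\nabla\chi_A|\gtrsim1$. By Lemma 2.5(2), its $L^2$ norm is $O(K/b)$. Therefore
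$$|\langle v,\mathcal A_bg\rangle|\lesssim Kb^{-1}X^{1/2}.$$

To estimate the other terms, put $h=H^{1/2}+s^{(-1+\eta)/2}$. Then $|m_1|+|m_2|\lesssim h$, and (4.8) gives $\int_I(h^2+|b_s|)\lesssim s_1^\eta$. From Lemma 2.5(1), Lemma 2.5(3) and (2.2),
$$|\langle|v|^2v-|Q_b|^2Q_b,g\rangle|+|m_1\langle v,\Lambda g\rangle|+|m_2\langle v,g\rangle|\lesssim_\eta e^{1/b}h+KA^{9/2}h^2,$$
$$|\langle\mathcal D,g\rangle|+|\langle v,g_s\rangle|\lesssim KA^3(s^{-1}+|b_s|),\qquad|\langle v,g\rangle|\lesssim KA .$$
After integration of (4.10) over $I$, these terms contribute $O_\eta(s_1^{9/10})$, by (4.9). We conclude that
$$s_1\lesssim\int_IKb^{-1}X^{1/2}.$$
The Cauchy–Schwarz inequality and (4.9) now give
$$\int_IbX\gtrsim\frac{s_1^{\eta/7}}{(\log s_1)^3}.$$
For large $s_0$ this contradicts (4.4), because $\beta$ is bounded. $\Box$

### 4.3. Total amount of focusing

**Lemma 4.4.** *For small $\delta$, we have $s_1\asymp\delta^{-1}\ell^{-2}$ and*
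$$N(s_1)=(1+O(\eta))\frac{C_*}{\delta\ell^3}.\tag{4.11}$$

**Proof.** Let $\bar s=\delta^{-1}\ell^{-4}$. We first show that $b>(\pi-2\eta)/\log s$ for $s_0\le s\le\min(\bar s,s_1)$. At a first point of equality we would have
$$b_s\le-\frac{\pi-2\eta}{s\log^2s}.$$
At such a point, however, (3.8) and (4.6) give
$$b_s\ge-Cs^{-(\pi-\eta)/(\pi-2\eta)}-C\delta\log s,$$
and $\delta\log s\le1/(s\log^3s)$. These bounds are incompatible for large $s_0$. The claim follows, and Lemma 4.3 implies $s_1>\bar s$.

On $[\bar s,s_1]$, the ratio $\log s/\ell$ tends to $1$ uniformly as $\delta\to0$. Put $k=2M_*\delta/d_0$. Whenever $b\le(\pi-2\eta)/\ell$, we have $\Gamma(b)\le\delta$. At those times (3.8) and (4.6) give $(b^2)_s\ge-(1+\eta)k$. Since $b(\bar s)>(\pi-2\eta)/\ell$, this proves the lower bound in
$$\frac{(\pi-2\eta)^2}{\ell^2}-(1+\eta)k(s-\bar s)\le b(s)^2\le\frac{(\pi+2\eta)^2}{\ell^2}-(1-\eta)k(s-\bar s).$$
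The upper bound follows from (4.2), (4.4) and (4.5).

Since $b(s_1)^2\le2\eta^2/\ell^2$, these inequalities give $s_1-\bar s=(1+O(\eta))\pi^2/(k\ell^2)$. Integrating them, we find
$$\int_{\bar s}^{s_1}b\,ds=(1+O(\eta))\frac{2\pi^3}{3k\ell^3}=(1+O(\eta))\frac{C_*}{\delta\ell^3}.$$
Finally, $N(s_0)$ is bounded as $\delta\to0$, and $\int_{s_0}^{\bar s}b\le\bar s$. Hence (4.3) gives (4.11). $\Box$

### 4.4. Arrest of the collapse

Let $\mu(t)=\max_{0\le t'\le t}\|u(t')\|_4$. We define the end of the first collapse by
$$t_\delta=\inf\big\{t:\ \mu(t)\ge\delta^{-1}\ \text{ and }\ \|u(t)\|_4\le\tfrac12\mu(t)\big\}.$$
The threshold $\delta^{-1}$ serves only to exclude oscillations that precede the collapse.

**Theorem 4.1.** *There is $\alpha>0$ with the following property. Let $u_0\in H^2(\mathbb R^2)$ be radial, with $E(u_0)<0$ and $M(u_0)\le M_*+\alpha$. Let $T$ be the blow-up time of the undamped solution. As $\delta=\nu+2\kappa\to0^+$ with $\nu,\kappa\ge0$, we have $t_\delta\to T$ and*
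$$\lim\ \delta|\log\delta|^3\log\max_{0\le t\le t_\delta}\|u(t)\|_\infty=\lim\ \delta|\log\delta|^3\log\max_{0\le t\le t_\delta}\|\nabla u(t)\|=\frac{\pi^3\|xQ\|^2}{12\|Q\|^2}.$$

**Proof.** Let $t_1=t(s_1)$. The solution stays bounded in $H^2$ on $[0,t_0]$ as $\delta\to0$. On $[s_0,s_1]$, the scale $\lambda$ decreases and $\|u\|_4^4=2M_*(1+O(\omega))\lambda^{-2}$. Thus $t_\delta>t_1$, and $\mu(t_1)\ge\delta^{-1}$ by (4.11). The first bound in (2.5) shows that $t_\delta<\infty$. By definition,
$$\|u(t)\|_4\ge\tfrac12\mu(t)\qquad(t_1\le t\le t_\delta).\tag{4.12}$$
We must show that little further focusing occurs after $t_1$. In Steps 1–3, $o(\cdot)$ refers to $\delta\to0$.

*Step 1: mass in a fixed ball.* Put
$$\sigma=\frac{4d_0\eta^2}{\ell^2},\qquad s'=s_1-\delta^{-1/2},\qquad R=\lambda(s')A(s'),\qquad \beta^R=\int\chi_R|u|^2-M_* .$$
By Lemma 4.3, (4.8) and (4.5), we have $\beta^R(s')\le\sigma/2$. By (4.2) and (4.3),
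$$R/\lambda(s_1)\ge\exp(\delta^{-1/3}).\tag{4.13}$$
Since $R$ is fixed, (2.8) gives
$$\frac{d\beta^R}{dt}\le-2\int\chi_R(\nu|\nabla u|^2+\kappa|u|^4)+C\Big(\frac{\|\nabla u\|}R+\frac1{R^2}\Big).\tag{4.14}$$
We call the last term the influx. On $[s',s_1]$ the scale $\lambda$ decays at a rate at least $c\eta/\ell$. The total influx there is therefore $O(\ell/(\eta A(s')))=o(\sigma)$, and $\beta^R(s_1)\le3\sigma/4$.

*Step 2: the ball becomes subcritical.* Let $s_2=s_1+3\sigma/(M_*\delta)$. Consider $s\ge s_1$ as long as $s\le s_2$, $t\le t_\delta$ and $\omega\le\omega_*$. By (4.12),
$$\lambda(s)^2\le17\lambda(s'')^2\qquad(s_1\le s''\le s).$$
Hence (3.9) and (4.6) give
$$\mathcal E_+(s)\le17\big(\mathcal E_+(s_1)+2\delta M_*(s-s_1)\big)\lesssim\sigma .$$
By (4.13), the total influx is $o(\sigma)$. Thus (4.14) gives
$$\beta^R(s)\le\sigma-\delta M_*(s-s_1).$$
Lemma 3.1 with $A=R/\lambda$ now yields $\omega^2\lesssim\sigma$, so the restriction $\omega\le\omega_*$ is never reached. By (3.4), $|N_s|\lesssim\sigma^{1/2}$. Therefore
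$$|N(s)-N(s_1)|\lesssim\frac{\sigma^{3/2}}\delta\lesssim\frac{\eta^3}{\delta\ell^3}.\tag{4.15}$$
If $t_\delta$ is reached during this step, we pass to Step 4. Otherwise $\beta^R\le-2\sigma$ at $t_2=t(s_2)$.

*Step 3: the subcritical stage.* Consider $t\ge t_2$ as long as $t\le t_\delta$ and $\beta^R\le-\sigma$. The radial Sobolev inequality gives $\int_{|x|\ge R}|u|^4\lesssim\|\nabla u\|/R$. Applying (2.1) to $\chi_R^{1/2}u$, we get
$$E(u)\ge\frac12\|\nabla u\|^2-\frac12\Big(1-\frac\sigma{M_*}\Big)\Big(\|\nabla u\|+\frac CR\Big)^2-\frac CR\|\nabla u\| .$$
By (2.1), (4.12) and (4.13), $R\|\nabla u\|\gtrsim\exp(\delta^{-1/3})$. Hence $E(u)\gtrsim\sigma\|\nabla u\|^2$.

The last estimate in (2.5) then becomes $dE/dt\lesssim\sigma^{-1}|dM/dt|\,E$. The total variation of $M$ is bounded, so
$$\|\nabla u(t)\|\le e^{C/\sigma}\lambda(s_2)^{-1}.\tag{4.16}$$
Also, (2.5) and (4.12) imply $t_\delta-t_2\lesssim\lambda(s_2)^2/\delta$. The total influx is thus at most
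$$C\delta^{-1}e^{C/\sigma}\lambda(s_2)/R .$$
This is $o(\sigma)$, because $\lambda(s_2)\lesssim\lambda(s_1)$, $1/\sigma\lesssim\ell^2/\eta^2$, and (4.13) holds. Therefore $\beta^R$ never returns to $-\sigma$, and (4.16) holds up to $t_\delta$.

*Step 4: conclusion.* Combining (4.11), (4.15) and (4.16), we obtain for small $\delta$
$$\log\max_{0\le t\le t_\delta}\|\nabla u(t)\|=(1+O(\eta))\frac{C_*}{\delta\ell^3}.$$
The implied constant is absolute, and $t_\delta$ does not depend on $\eta$. Letting $\eta\to0$ proves the gradient limit.

For the amplitude, the lower bound follows from
$$\|u(t_1)\|_\infty\ge\|u(t_1)\|_4^2/\|u(t_1)\|\gtrsim\lambda(s_1)^{-1}.$$
The Brezis–Gallouët inequality [4] and (2.5) give, for small $\delta$,
$$\|u\|_\infty\lesssim1+\|u\|_{H^1}\log^{1/2}(2+\|u\|_{H^2})\lesssim1+\delta^{-1/2}\|u\|_{H^1}.$$
This proves the matching upper bound.

Finally, (2.5) and (4.12) give $t_\delta-t_1\lesssim\lambda(s_1)^2/\delta\to0$. By (4.1)–(4.3),
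$$t_1-t_0=\int_{s_0}^{s_1}\lambda^2\,ds\lesssim\frac{\lambda(s_0)^2\log s_0}\eta\lesssim\frac{\log s_0}{\eta\,|E(u_0)|\,s_0^{1/2}} .$$
Letting $t_0\to T$ shows that $t_\delta\to T$. $\Box$

**Remark 4.1.** Together with (2.5), the theorem gives
$$\log\log\sup_{t\ge0}\|u(t)\|_\infty\sim|\log\delta| .$$
Thus, even for one fixed datum, (1.1) admits no amplitude bound of the form $\exp(C\delta^{-\theta})$ with $\theta<1$, and in particular no bound polynomial in $1/\delta$.

## 5. Conclusions

We obtained the leading asymptotics of the logarithm of the peak reached in a weakly dissipative collapse. Viscosity and nonlinear damping enter only through $\nu+2\kappa$, and the leading constant is independent of the datum. The result covers radial data near the critical mass and relies, like the undamped theory, on the spectral property of [13]. It describes the first collapse. We have not excluded a later refocusing, for which we only have the upper bound $e^{C/\delta}$.

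## Appendix A: The proof of Lemma 2.4

Choose $z_0\in(1,2)$ with
$$\int_0^{z_0}(1-z^2/4)^{1/2}\,dz>\frac\pi2-\frac\eta8 .$$
Choose a smooth even function $V$, constant for large $|z|$, such that $V(z)=z^2/4$ for $|z|\le z_0$ and $0\le V\le\min(z^2/4,1-\theta)$ for some $\theta>0$. Put $V_b=V(b|y|)$. We solve
$$P=G_bP^3,\qquad G_b=(-\Delta+1-V_b)^{-1}.$$

We work with real radial functions in $H^j$, $j\ge2$, with the weight $e^{\tau\sqrt{1+|y|^2}}$, where $\tau>0$ and $18\tau^2<\theta$. The resolvent $G_b$ is uniformly bounded for all weight exponents up to $3\tau$. The derivatives of $V_b$ in $b$ grow at most polynomially in $y$, while $P^3$ carries the exponent $3\tau$. Hence $(b,P)\mapsto G_bP^3$ is smooth.

At $(0,Q)$, the derivative of $P-G_bP^3$ in $P$ is $G_0L_+$, where $L_+=-\Delta+1-3Q^2$. This operator is invertible on radial functions [21]. The implicit function theorem gives $P_b$, which is even in $b$ by uniqueness. Its Taylor coefficients at $b=0$ involve only the germ of $V$ at $0$, so they do not depend on $\eta$.

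In particular, $P_b=Q+\frac14b^2\rho+O(b^4)$ with $L_+\rho=|y|^2Q$. Since $L_+\Lambda Q=-2Q$,
$$(Q,\rho)=-\tfrac12(\Lambda Q,|y|^2Q)=\tfrac12\|yQ\|^2 .$$
This proves the mass expansion.

Let $S_b(r)=\int_0^r(1-V(br'))^{1/2}\,dr'$ and $Y=e^{-(1-\eta/8)S_b}$. Outside a ball depending only on $\eta$, and for small $b$, we have $P_b^2\le\eta\theta/16$. There
$$\frac{\Delta Y}Y\le\Big(1-\frac\eta8\Big)(1-V_b)+C_\eta|b|\le1-V_b-P_b^2 .$$
The maximum principle and interior elliptic estimates give
$$|P_b|+|\nabla P_b|\lesssim_\eta e^{-(1-\eta/8)S_b(|y|)}.\tag{A.1}$$
By (2.9),
$$\Psi_b=\big(\tfrac14b^2|y|^2-V_b\big)Q_b .$$
This function is supported in $|y|\ge z_0/|b|$. Since $2(1-\eta/8)(\pi/2-\eta/8)>\pi-\eta$, its bound follows from (A.1) after decreasing $b_*$. $\Box$

## Appendix B: The proof of Lemma 2.5

Define
$$\phi_b(y)=\frac K\pi\int_0^1w(\tau)\,e^{-ib\tau|y|^2/2}\,d\tau,\qquad w(\tau)=\tau^{-\frac12+\frac i{2b}}(1-\tau)^{-\frac12-\frac i{2b}} .$$
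Euler's reflection formula gives $\phi_b(0)=1$. For $G=e^{-ib\tau|y|^2/2}$,
$$\mathcal A_bG=2ib\,\tau(1-\tau)\,G_\tau+\big(ib(1-2\tau)-1\big)G .$$
Integration by parts in $\tau$ shows that $\mathcal A_b\phi_b=0$. Since $\int_0^1|w|=\pi$, assertion (1) follows by differentiating under the integral.

For (2), put $z=b|y|^2/2$. Remove the intervals of length $1/z$ at both ends of $[0,1]$, and integrate by parts on the remainder. Since $|w'|\lesssim b^{-1}(\tau(1-\tau))^{-3/2}$, we get
$$\Big|\int_0^1we^{-iz\tau}\,d\tau\Big|+\Big|\int_0^1\tau we^{-iz\tau}\,d\tau\Big|\lesssim b^{-1}z^{-1/2}.$$
This proves (2).

By (2.9), $\phi_b=J_b\,e^{-ib|y|^2/4}$, where $J_b$ is the real radial solution of
$$\Delta J_b=\big(1-\tfrac14b^2|y|^2\big)J_b,\qquad J_b(0)=1 .$$
For $r\le2/b$, comparison with the modified Bessel function $I_0$ gives $1\le J_b(r)\le I_0(r)\le e^r$. In the same range, $S_b(r)\ge\pi r/4$ by concavity of $r\mapsto\int_0^r(1-b^2r'^2/4)^{1/2}\,dr'$. For $r\ge2/b$,
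$$|J_b(r)|\le e^{\pi/(2b)},\qquad S_b(r)\ge\frac\pi{2b}+\sqrt\theta\,\Big(r-\frac2b\Big).$$
These bounds and (A.1) prove (3).

They also show that $|P_b^3J_b|\lesssim_\eta e^{-r}$ for $r\le2/b$, and that its integral over $r\ge2/b$ tends to zero. Hence $|Q_b|^2Q_b\bar\phi_b=P_b^3J_b\to Q^3I_0$ in $L^1$, which proves (4). $\Box$

## References

[1] P. Antonelli, C. Sparber, Global well-posedness for cubic NLS with nonlinear damping, Comm. Partial Differential Equations 35 (2010).

[2] P. Antonelli, R. Carles, C. Sparber, On nonlinear Schrödinger type equations with nonlinear damping, Int. Math. Res. Not. (2015).

[3] M. Bartuccelli, P. Constantin, C. R. Doering, J. D. Gibbon, M. Gisselfält, On the possibility of soft and hard turbulence in the complex Ginzburg–Landau equation, Physica D 44 (1990).

[4] H. Brezis, T. Gallouët, Nonlinear Schrödinger evolution equations, Nonlinear Anal. 4 (1980).

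[5] M. Darwich, Blowup for the damped $L^2$-critical nonlinear Schrödinger equation, arXiv:1101.2763.

[6] M. Darwich, On the $L^2$-critical nonlinear Schrödinger equation with a nonlinear damping, arXiv:1206.6082.

[7] M. Darwich, L. Molinet, Some remarks on the nonlinear Schrödinger equation with fractional dissipation, arXiv:1511.08577.

[8] S. Dyachenko, A. C. Newell, A. Pushkarev, V. E. Zakharov, Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schrödinger equation, Physica D 57 (1992).

[9] G. Fibich, Self-focusing in the damped nonlinear Schrödinger equation, SIAM J. Appl. Math. 61 (2001).

[10] G. Fibich, M. Klein, Continuations of the nonlinear Schrödinger equation beyond the singularity, Nonlinearity 24 (2011).

[11] G. Fibich, M. Klein, Nonlinear-damping continuation of the nonlinear Schrödinger equation – a numerical study, Physica D 241 (2012).

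[12] G. Fibich, D. Levy, Self-focusing in the complex Ginzburg–Landau limit of the critical nonlinear Schrödinger equation, Phys. Lett. A 249 (1998).

[13] G. Fibich, F. Merle, P. Raphaël, Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schrödinger equation, Physica D 220 (2006).

[14] G. Fibich, G. Papanicolaou, Self-focusing in the perturbed and unperturbed nonlinear Schrödinger equation in critical dimension, SIAM J. Appl. Math. 60 (1999).

[15] F. Merle, P. Raphaël, Sharp upper bound on the blow-up rate for the critical nonlinear Schrödinger equation, Geom. Funct. Anal. 13 (2003).

[16] F. Merle, P. Raphaël, On universality of blow-up profile for $L^2$ critical nonlinear Schrödinger equation, Invent. Math. 156 (2004).

[17] F. Merle, P. Raphaël, The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schrödinger equation, Ann. of Math. 161 (2005).

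[18] F. Merle, P. Raphaël, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schrödinger equation, J. Amer. Math. Soc. 19 (2006).

[19] T. Passot, C. Sulem, P. L. Sulem, Linear versus nonlinear dissipation for critical NLS equation, Physica D 203 (2005).

[20] M. I. Weinstein, Nonlinear Schrödinger equations and sharp interpolation estimates, Comm. Math. Phys. 87 (1983).

[21] M. I. Weinstein, Modulational stability of ground states of nonlinear Schrödinger equations, SIAM J. Math. Anal. 16 (1985).
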